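# A Polynomial-Time Approximation Scheme for Finite-Horizon Bayesian Bandits

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the finite-horizon Bayesian bandit problem there are $n$ arms with independent known priors, and the goal is to maximize the expected total reward of $T$ plays. The best known polynomial-time approximation ratio was $1/2-\varepsilon$. We obtain $1-\varepsilon$ for Bernoulli arms with arbitrary priors, and more generally for any fixed finite set of nonnegative rewards. For arbitrary rewards in $[0,1]$ we obtain $(1-\varepsilon)\mathrm{OPT}-C(\varepsilon)$, where the additive term does not depend on $n$, $T$ or the priors. Our policies extend the sequential policies of Guha and Munagala. They sweep through the arms a constant number of times, run a single-arm strategy on each arm, and share one bit after each sweep.

## 1. Introduction

### The problem

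Arm $i$ has an unknown distribution $\mathcal D_i$ on a finite set of observations. The $\mathcal D_i$ are drawn independently from known priors. A play of arm $i$ returns a fresh sample from $\mathcal D_i$. Each observation carries a reward in $[0,B]$, and $\theta_i$ is the mean reward under $\mathcal D_i$. Let $V(T)$ be the largest expected total reward of an adaptive policy that makes $T$ plays.

As in [3, 5], the input lists each arm's posterior states up to depth $T$, with rational transition probabilities and posterior means $r(u)=\mathbb E[\theta_i\mid u]$. The depth $|u|$ of a state is the number of plays leading to it. The root of arm $i$ is $\rho_i$. A Bernoulli arm has $O(T^2)$ states, whatever its prior.

### Previous results

The Bernoulli problem goes back to Bradt, Johnson and Karlin [1]. Dynamic programming solves it in exponential time. The Gittins index [2] solves the discounted problem, but is not optimal for a finite horizon.

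Guha and Munagala [3] studied a different objective, the value of a single arm chosen after exploration. Their method computes one policy per arm from a linear program and runs these policies one after another. For total reward, this method gave ratio $1/8$ (Farias and Madan [4]) and then $1/2-\varepsilon$ (Guha and Munagala [5]). The ratio $1/2$ is tight against that linear program [5]. To my knowledge no better ratio was known, even for Bernoulli arms.

Several related results leave this question open.

- For general Markov-chain arms, ratios $1/48$ [6] and $4/27$ [7] are known.
- For the objective of [3], Guha [8] recently obtained $0.43$. He also obtained $1-1/e-o(1)$ for bounded observations in a non-vanishing regime.
- Approximation schemes, some with extra capacity, exist for stochastic knapsack and probing problems [9–12]. They use each item once. A bandit policy can return to any of many partly explored arms.
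- An additive scheme exists for the different problem of labelling all arms [13].
- Regret bounds of order $B\sqrt{nT}$ are vacuous when $n\ge T$.

### New results

**Theorem 1.** Fix $\varepsilon>0$ and $B\ge1$. Suppose each arm has at most one observation of reward $0$, and all its other observations have rewards in $[1,B]$. Then a policy with expected reward at least $(1-\varepsilon)V(T)$ can be computed in polynomial time.

This covers Bernoulli arms with arbitrary, non-identical priors. After scaling, it covers any fixed finite set of nonnegative rewards when the observation is the reward.

**Theorem 2.** For every $\varepsilon>0$ there are a constant $C(\varepsilon)$ and a polynomial-time algorithm with the following guarantee. For arbitrary observations with rewards in $[0,B]$, its policy earns at least $(1-\varepsilon)V(T)$ whenever $V(T)\ge C(\varepsilon)B$. In particular, it always earns at least $(1-\varepsilon)V(T)-C(\varepsilon)B$.

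The constant $C(\varepsilon)$ and the exponent of the running time are very large. The theorems give no multiplicative guarantee for arbitrary rewards when $V(T)<C(\varepsilon)B$, or for abstract martingale arms.

### Method

We keep the key idea of [3], sequential execution of single-arm policies described by flow linear programs. We repeat the sweep a constant number of times, with one public bit per sweep, and call the result a *protocol*.

Section 3 shows how to optimize over protocols. Sections 4 and 5 show that protocols are nearly optimal when $V(T)$ is small and when it is large, respectively.

The use of blocks and signatures is inspired by [9–11], and the sampled tree in Section 5 by sparse sampling [14]. Truncating Bayesian arms once their means are well estimated also appears in [8]. Apart from standard facts, the proofs are self-contained.

## 2. A potential function and rare events

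Throughout Sections 2–5, assume $\varepsilon\le10^{-3}$, $T\ge1/\varepsilon$ and $V=V(T)>0$. Constants in $O(\cdot)$ are absolute.

A play of arm $i$ in state $u$ may be credited with $\theta_i$ or with $r(u)$. The expectations agree, including on any event determined before the play.

Put $H=\varepsilon^{-2}$. A state $u$ is a **jackpot** if $Tr(u)>HV$. Every root satisfies $Tr(\rho_i)\le V$.

Let $\lambda=40V/T$. Let $U(u)$ be the largest expected reward of a single-arm stopping rule started at $u$, net of a price $\lambda$ per play, among rules that never pass depth $2T$. Then $U\ge0$, and

$$r(u)+\mathbb E\,U(\text{next state})\le U(u)+\lambda\qquad(|u|<2T),\tag{1}$$

$$Tr(u)-40V\le U(u)\le 2Tr(u)\qquad(|u|\le T).\tag{2}$$

Consider a policy that starts in a joint state $s$, makes at most $t$ plays and keeps all depths at most $2T$. By (1), its expected reward from a set $I$ of arms is at most

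$$\lambda t+\sum_{i\in I}U(s_i).\tag{3}$$

The next lemma is the sequential rounding argument of [3, 5].

**Lemma 3.** $\sum_iU(\rho_i)\le8V$.

*Proof.* Let the optimal rule for arm $i$ make $\tau_i\le2T$ plays. Put $R_i=\mathbb E[\theta_i\tau_i]$, so $R_i\ge\lambda\mathbb E\tau_i$. Let $\alpha=\min\{1,\,T/(4\sum_i\mathbb E\tau_i)\}$.

Visit the arms in order, run each rule independently with probability $\alpha$, and stop at time $T$. By Markov's inequality, with probability at least $1/2$ at least $T/2$ plays remain when arm $i$ is reached. This event is independent of arm $i$. On it, the rule, if run, gets at least $\tau_i/4$ plays. Hence $V\ge\frac\alpha8\sum_iR_i$.

If $\alpha<1$, this gives $V\ge\lambda T/32>V$. So $\alpha=1$ and $\sum_i U(\rho_i)\le\sum_i R_i\le8V$. ∎

Part (b) of the next lemma says that, on a rare event, committing to the arm with the best posterior mean loses little.

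**Lemma 4.** Consider a policy that starts at the roots and makes at most $T$ plays. Let $\sigma$ be a stopping time, let $u_i$ be the states at $\sigma$, and put $r^*=\max_ir(u_i)$.

(a) We have $\mathbb E[Tr^*]\le88V$ and $\mathbb E\sum_{i:\,u_i\text{ jackpot}}Tr(u_i)\le96V$.

(b) Let the event $A$ and the number $L$ be determined at $\sigma$. Suppose the policy makes at most $L$ further plays, with total reward $\Gamma$. Then
$$\mathbb E[\Gamma;A]\le\mathbb E[Lr^*;A]+O(V)\sqrt{\Pr(A)}.$$

(c) For $T'\le T$, we have $V(T')\ge(1-88(T-T')/T)\,V$.

*Proof.* Write $U_i=U(u_i)$. By (1) and Lemma 3, $\mathbb E\sum_iU_i\le48V$ at every stopping time. By (2), $Tr^*\le40V+\sum_i U_i$, and $Tr(u)\le2U(u)$ for a jackpot $u$. This proves (a). Thus each play has expected reward at most $88V/T$, which proves (c).

For (b), let $\Psi=\sum_{i\ne j}U_iU_j$. By (1), a play increases $\Psi$ by at most $2\lambda\sum_jU_j$ in conditional expectation. So at time $\sigma$,
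$$\mathbb E\Psi\le64V^2+2\lambda T\cdot48V=O(V^2).$$
Let $Z=\sum_iU_i-\max_iU_i$. Then $Z^2\le Z\sum_iU_i\le\Psi$.

Let $i^*$ attain $r^*$. If $i^*$ does not maximize $U_i$, then $U_{i^*}\le Z$, and (2) gives $\max_iU_i\le2Tr^*\le2Z+80V$. So in all cases $\sum_{i\ne i^*}U_i\le3Z+80V$.

Given the history at $\sigma$, arm $i^*$ earns at most $Lr^*$ afterwards. By (3), the other arms earn at most $3Z+120V$. Cauchy–Schwarz finishes the proof. ∎

Below, $\pi_0$ is a deterministic optimal policy for horizon $T_0=\lfloor(1-\varepsilon)T\rfloor$. By (c), it earns at least $(1-O(\varepsilon))V$.

## 3. Protocols and how to optimize them

A **$d$-round protocol** consists of one local strategy per arm. In each round the arms are visited in order. A local strategy plays its arm zero or more times, never past depth $2T$, and then may raise a flag.

After the round, one bit is appended to a public *transcript*: whether any flag was raised. A local strategy sees only its own observations, its private randomness and the transcript.

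Let $n_{il}$ be the number of plays of arm $i$ in round $l$, and let $S_l$ be the total number of plays in rounds $1,\dots,l$. Define
$$\operatorname{val}_t(\Pi)=\sum_{l,i}\mathbb E\big[\theta_in_{il}\mathbf 1\{S_l\le t\}\big].$$
Running $\Pi$ and stopping after $\lfloor t\rfloor$ plays earns at least $\operatorname{val}_t(\Pi)$.

**Broadcasts.** One arm can send one of $M$ messages in $\lceil\log_2(M+1)\rceil$ rounds without plays. The all-zero word means silence. If several arms send at once, the protocol may behave arbitrarily, and we use only that its further value is nonnegative.

**Forced runs.** For $\omega\in\{0,1\}^{l-1}$, the run *forced by $\omega$* executes rounds $1,\dots,l$ while showing each arm the bits of $\omega$, regardless of the flags. In a forced run the arms are independent.

Couple the forced and real runs using the same randomness. By induction on the rounds, the real transcript begins with $\omega$ exactly when the round-by-round ORs of the forced flags equal $\omega$. In that case the two runs agree through round $l$.

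**Proposition 5.** For fixed $d$ and $\varepsilon$, one can compute in polynomial time a protocol $\widehat\Pi$ with
$$\operatorname{val}_{(1+2\varepsilon)T}(\widehat\Pi)\ge\operatorname{val}_{(1+\varepsilon)T}(\Pi)-O(\varepsilon)V$$
for every $d$-round protocol $\Pi$. Only states of depth at most $(1+\varepsilon)T$ are used.

*Proof.* Forbidding greater depths does not decrease $\operatorname{val}_{(1+\varepsilon)T}$, so we forbid them.

*Smoothing the deadline.* Let $\varphi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1+\varepsilon]$, and equal to $0$ from $1+2\varepsilon$ on. Apply the Weierstrass theorem to $y\mapsto\varphi(-\ln y)/y$ on $[0,1]$. This gives a rational polynomial $P$, depending only on $\varepsilon$, with
$$|P(e^{-s})-\varphi(s)|\le\varepsilon e^{-s}\qquad(s\ge0).$$
Put $J(\Pi)=\sum_{l,i}\mathbb E[\theta_in_{il}P(e^{-S_l/T})]$. By (3) and Lemma 3,
$$\sum_{l,i}\mathbb E[\theta_in_{il}e^{-S_l/T}]\le\sum_{k\ge1}e^{1-k}\operatorname{val}_{kT}(\Pi)\le\sum_{k\ge1}e^{1-k}(8+40k)V=O(V).$$
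Therefore
$$\operatorname{val}_{(1+\varepsilon)T}-O(\varepsilon)V\le J\le\operatorname{val}_{(1+2\varepsilon)T}+O(\varepsilon)V.$$
It suffices to maximize $J$ to within $O(\varepsilon)V$.

*Factorization.* Split the round-$l$ term of $J$ according to the transcript $\omega\in\{0,1\}^{l-1}$, and pass to the forced run. By inclusion–exclusion, the indicator that the ORs equal $\omega$ is a signed sum of indicators that no arm raises a flag in some set $A$ of rounds. Expand $P$ into monomials of degrees $q$. Independence gives
$$J=2v\sum_{\alpha=(\omega,A,q)}c_\alpha\sum_ib_{i\alpha}\prod_{j\ne i}a_{j\alpha}.\tag{4}$$
Here $v=T\max_ir(\rho_i)\le V$. The number $D$ of indices $\alpha$ and the coefficients $c_\alpha$ depend only on $d$ and $\varepsilon$. The remaining quantities are
$$a_{i\alpha}=\mathbb E\,w_{i\alpha},\qquad b_{i\alpha}=\frac{\mathbb E[\theta_in_{il}w_{i\alpha}]}{2v},$$
where, in the run forced by $\omega$,
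$$w_{i\alpha}=e^{-q(n_{i1}+\dots+n_{il})/T}\,\mathbf 1\{i\text{ raises no flag in the rounds }A\}.$$
Both $a_{i\alpha}$ and $b_{i\alpha}$ lie in $[0,1]$.

*One arm.* A local configuration consists of $\omega$, the arm's earlier flags, its depth at the start of the round, and its current state. There are polynomially many configurations. For each, introduce variables for the probabilities, in the forced run, of being there and playing, of ending the round there with a flag, and of ending it there without one.

These variables obey linear flow conservation. The flow that ends a round under $\omega$ starts the next round under both $\omega0$ and $\omega1$. Every local strategy gives a feasible flow. Conversely, every feasible flow is realized by acting with probabilities proportional to the variables.

The vector $(a_{i\alpha},b_{i\alpha})_\alpha$ is linear in the flow, since $\theta_i$ may be replaced by the posterior mean at the end of the round. Divide $[0,1]^{2D}$ into cubes of side $\xi$. For each cube, linear programming finds a strategy whose vector lies in that cube, if one exists.

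*All arms.* For each $\alpha$, track the pair
$$x=\prod_{j\le k}a_{j\alpha}\in[0,1],\qquad y=\sum_{i\le k}b_{i\alpha}\prod_{j\le k,\,j\ne i}a_{j\alpha}\in[0,n].$$
Adding an arm maps $(x,y)$ to $(xa,\,ya+xb)$. Process the arms in order. Extend every retained prefix by every strategy found above, and retain one prefix per cube of side $\xi$.

Fix any target protocol. By induction, after $k$ arms some retained prefix is within $2k\xi$ of the target in every $x$, and within $O(kn\xi)$ in every $y$. Rounding the exponentials to rationals within $\xi$ adds errors of the same order.

Take $\xi=\varepsilon/(n^2(1+\sum_\alpha|c_\alpha|))$ and return the retained protocol that maximizes (4). The number of cubes is polynomial. ∎

The next two sections prove only the existence of good protocols. There we take an arm's state to be its entire observation history.

## 4. Protocols when the optimum is small

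**Proposition 6.** For all $\varepsilon$ and $C$ there is $d$ such that the following holds. Under the reward assumption of Theorem 1, if $V\le C$, then some $d$-round protocol has $\operatorname{val}_{(1+\varepsilon)T}\ge(1-O(\varepsilon))V$.

In this section, an outcome of a play is **quiet** if its reward is $0$ and the new state is not a jackpot. Otherwise it is **loud**. Each play has at most one quiet outcome.

A **batch policy** starts in a jackpot-free joint state with a budget of plays. In a batch it chooses numbers $m_i$ and plays each arm $i$ until the arm has had $m_i$ plays or a loud outcome. The budget is charged $\sum_im_i$ and must stay nonnegative. After the batch:

- If two or more arms were loud (a *collision*), the policy stops.
- If exactly one arm was loud and it reached a jackpot, the policy spends its remaining budget on that arm and stops.
- Otherwise it may stop or start another batch.

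### 4.1 A constant number of batches suffices

**Lemma 7.** Under the assumptions of Proposition 6, some batch policy with budget $T$ and at most $Q=Q(\varepsilon,C)$ batches earns at least $(1-O(\varepsilon))V$.

*Proof.* Put
$$k=\lceil(C+1)/\varepsilon^3\rceil,\qquad\beta=\varepsilon^3/k,\qquad Q=\big\lceil\varepsilon^{-3}\big(k+1+2(C+98)/\beta\big)\big\rceil.$$
The *mass* of a play is $1/T+h+j/V$. Here $h$ is its probability of being loud, and $j=\mathbb E[Tr(u');\,u'\text{ is a jackpot}]$, where $u'$ is the next state.

*A policy that works ahead.* Define a policy $\pi_1$ that simulates $\pi_0$. It stores observations that $\pi_0$ has not yet requested, and answers requests from the store whenever possible.

When a new play is needed, $\pi_1$ lists the new plays that $\pi_0$ would request if all of them were quiet. The list ends when $\pi_0$ halts, or with a play that cannot be quiet. The next batch is the longest prefix of mass at most $\beta$. If the first play alone has greater mass, the batch is that play.

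Let $\sigma$ be the end of the first batch after which one of these *triggers* holds:

- there is a jackpot;
- there was a collision;
- $k$ batches have contained a loud outcome;
- $Q$ batches have been made.

If $\pi_0$ halts first, $\sigma$ is that time. After $\sigma$, the policy $\pi_1$ finishes the simulation one play at a time.

All planned plays of a quiet batch or a one-play batch are requested by $\pi_0$. There are at most $k$ other batches, and each plans at most $\beta T$ plays. So the planned plays and the plays after $\sigma$ total at most $T_0+k\beta T\le T$. In particular, the remaining budget $L$ bounds the number of plays after $\sigma$. Also, $\pi_1$ earns at least as much as $\pi_0$.

*The triggers are rare.* The expected number of nonzero rewards is at most $V\le C$. By Lemma 4(a), the expected number of jackpots at $\sigma$ is at most $96\varepsilon^2\le1$. So up to time $\sigma$, the expected number of loud outcomes is at most $C+1$. Again by Lemma 4(a), the expected mass of the executed plays is at most $1+(C+1)+96$.

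A quiet batch together with the first play of the next batch has mass greater than $\beta$. Hence the expected number of batches is at most $k+1+2(C+98)/\beta$. By Markov's inequality, each of the last two triggers has probability at most $\varepsilon^3$.

Now consider a batch with several planned plays. Let $h_i$ be the probability that arm $i$ is loud. Let $j_i$ be its expected jackpot value $\mathbb E[Tr;\text{ jackpot}]$. Then $\sum_i h_i\le\beta$ and $\sum_i j_i\le\beta V$.

The arms are independent within the batch. So a collision has probability at most $\beta\sum_i h_i$, and the expected jackpot value occurring in a collision is at most $\beta V\sum_i h_i$. Summed over batches, these bounds have expectations at most $\beta(C+1)\le\varepsilon^3$ and $\varepsilon^3V$, respectively.

*The batch policy.* Follow $\pi_1$ until $\sigma$. Then commit to the jackpot if the rules require it, and stop.

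The commit event has probability at most $96\varepsilon^2$, so by Lemma 4(b) it costs $O(\varepsilon)V$. The event $A$ of any other triggered stop has probability at most $3\varepsilon^3$. On $A$, a jackpot is present only if there was a collision. Hence
$$\mathbb E[Tr^*;A]\le3\varepsilon^3HV+\varepsilon^3V.$$
By Lemma 4(b), this event also costs $O(\varepsilon)V$. ∎

### 4.2 A constant number of bits suffices

A batch policy knows which arm was loud, and a protocol cannot afford to transmit that name. We will let the loud arm stand in for one of a constant number of representatives.

Put $W(s)=2\lambda T+\sum_iU(s_i)$. Then $W(s)\ge V$, and by (3) it bounds the expected reward of $2T$ plays from $s$.

**Lemma 8.** For every $q\ge0$ and $\gamma\in(0,1)$ there is $d(q,\gamma,\varepsilon)$ with the following property. Suppose a batch policy from $s$ has at most $q$ batches, budget $t\le T-\max_i|s_i|$, and expected reward $F$. Then some $d(q,\gamma,\varepsilon)$-round protocol from $s$ has
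$$\operatorname{val}_{t+\gamma T}\ge F-\gamma W(s).$$

*Proof.* We use induction on $q$. The case $q=0$ is trivial. Let $(m_i)$ be the first batch, and put
$$\xi=\gamma/6,\qquad d=d(q-1,\xi,\varepsilon),\qquad t'=t-\sum_im_i+\xi T.$$

The protocol performs this batch in its first round, and then a loud arm broadcasts. On silence, it uses the protocol given by induction. On the message "jackpot", the sender is played for the remaining budget.

It remains to handle the outcomes $e$ in which exactly one arm $i(e)$ is loud and there is no jackpot. The loud arm can identify $e$, since the other arms' quiet histories are unique. Let $s_e$ be the resulting joint state and $F_e$ the batch policy's continuation reward. Induction gives a $d$-round protocol $\Pi_e$ with
$$v_e:=\operatorname{val}_{t'}(\Pi_e)\ge F_e-\xi W(s_e).$$

*Signatures.* A *cell* is a triple $c=(\omega,f,g)$ with $\omega,f\in\{0,1\}^{l-1}$, $l\le d$, and an integer $0\le g\le2/\xi$. Consider the strategy of arm $i(e)$ in $\Pi_e$, forced by $\omega$. Say that $c$ occurs if its first $l-1$ flags are $f$ and its number of plays through round $l$ lies in $[g\xi T,(g+1)\xi T)$. Put
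$$a_c=\Pr(c),\qquad b_c=\mathbb E[\theta_{i(e)}n_{i(e),l};\,c].$$
Since the arm is not at a jackpot, $b_c\le2HV$.

Define $\operatorname{val}'$ like $\operatorname{val}_{t'}$, but round this distinguished strategy's play count down to a multiple of $\xi T$ in each test $S_l\le t'$. Then
$$\operatorname{val}_{t'}\le\operatorname{val}'\le\operatorname{val}_{t'+\xi T}.$$
By independence in forced runs,
$$\operatorname{val}'=\sum_c(a_cX_c+b_cY_c).\tag{5}$$
Here $Y_c$ is the probability that the other strategies' flags, ORed with $f$, give $\omega$, and that these strategies make at most $t'-g\xi T$ plays through round $l$. The number $X_c$ is their expected round-$l$ reward on that event. Neither depends on the distinguished strategy.

Partition the outcomes $e$ into classes such that, within a class, each $a_c$ and each $b_c/V$ varies by at most $\xi/(2\cdot\#\text{cells})$. The number of classes is bounded in terms of $d$, $\xi$ and $H$.

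*Representatives.* In each class choose an outcome $e$ with the largest $v_e$. Call an arm $i\ne i(e)$ *important* if its own terms in $\operatorname{val}_{t'}(\Pi_e)$ sum to more than $\xi v_e$. There are at most $1/\xi$ important arms.

Let $e'$ be an outcome in this class. If $i(e')$ is not important, its representative is $e$. Otherwise, its representative is a fixed outcome of largest value among those in the class with loud arm $i(e')$.

The total number of representatives is bounded. If $e$ represents $e'$, then $v_e\ge v_{e'}$. Moreover, either $i(e)=i(e')$, or arm $i(e')$ contributes at most $\xi v_e$ to $v_e$.

*The continuation.* On outcome $e'$, the loud arm broadcasts the name of its representative $e$. It then follows its own strategy from $\Pi_{e'}$. Every arm other than $i(e)$ and $i(e')$ follows $\Pi_e$. This is possible because such an arm has the same state in $s_e$ and $s_{e'}$.

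If $i(e)\ne i(e')$, arm $i(e)$ does nothing. In that case arm $i(e')$ also simulates the strategy that $\Pi_e$ prescribes for it from its quiet state. The simulation uses private randomness and no real plays. The arm raises a flag whenever either of its two strategies does.

This continuation is obtained from $\Pi_e$ in two steps.

1. If $i(e)\ne i(e')$, replace arm $i(e')$ by its simulation. The law of the flags is unchanged and the play counts only decrease. At most $\xi v_e$ is lost.
2. Replace the distinguished strategy by the one from $\Pi_{e'}$, which is in the same class. In (5) we have $Y_c\le1$, and $X_c\le W(s_{e'})$ by (3). At most $\xi W(s_{e'})$ is lost.

So the continuation has
$$\operatorname{val}_{t'+\xi T}\ge(1-\xi)v_{e'}-\xi W(s_{e'})\ge F_{e'}-3\xi W(s_{e'}).$$

By (1), the expected value of $W$ after the first batch is at most $W(s)+\lambda T\le2W(s)$. The total loss is therefore at most $6\xi W(s)=\gamma W(s)$. The deadline used is $t+2\xi T\le t+\gamma T$, and the number of rounds is bounded. ∎

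At the roots, $W\le88V$. Lemmas 7 and 8, with $\gamma=\varepsilon$, prove Proposition 6.

## 5. Protocols when the optimum is large

**Proposition 9.** For every $\varepsilon$ there are $C$ and $d$ such that, if $V\ge CB$, some $d$-round protocol has $\operatorname{val}_{(1+\varepsilon)T}\ge(1-O(\varepsilon))V$.

The proof has four steps. We first arrange that no single arm matters much until it sets a new record. We then sample a tree of bounded size from the resulting policy. Next we reproduce the statistics of that tree with independent single-arm strategies. Finally we run those strategies as a protocol.

Scale the rewards so that $V=1$. Then $B\le1/C$ and $T\ge C$. Put $K=\lfloor H/\varepsilon\rfloor$. We choose the constants
$$\Lambda,\quad1/\beta,\quad1/\zeta,\quad1/\eta,\quad1/\delta,\quad C$$
in this order, each sufficiently large in terms of $\varepsilon$ and its predecessors. Let $m\in[\delta T,2\delta T]$ be an even integer and let $M=\lfloor\varepsilon/(2\delta)\rfloor$. Thus $Mm\le\varepsilon T$.

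The words *quiet*, *loud* and *mass* are defined afresh in this section.

### 5.1 Making every arm small

An arm is **live** before depth $m$ and **mature** once it reaches depth $m$. To **complete** an arm is to play it until it is mature.

A mature state $u$ has **level** $\lfloor Tr(u)/\varepsilon\rfloor\le K$, unless it is a jackpot, in which case its level is $\infty$. In this section we act only on jackpots at mature states. The **current level** $\ell$ is the largest level of a mature arm, or $0$ if there is none.

For a live state $u$, let $u'$ be the state reached by completion. Call $u$ **urgent** at level $\ell$ if
$$\Pr(u'\text{ has level}>\ell)+\mathbb E[Tr(u');\,u'\text{ is a jackpot}]\ge\eta.$$
A non-urgent state stays non-urgent when $\ell$ rises. It also has $Tr(u)\le H+1$, since $r(u)=\mathbb E\,r(u')$.

**The opening** repeatedly completes the lowest-numbered urgent arm. It ends when no arm is urgent, when a jackpot appears, or after $M$ completions. In the last case we discard all live arms.

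If there is no jackpot, the opening ends in a *position*. This consists of a level, an elapsed time, and a set of live arms at non-urgent roots. The position is determined by the sequence of levels found.

**A move** on a live arm in a non-urgent state $u$ is defined as follows.

- If the masses of the arm's earlier moves total at least $\eta$, complete the arm.
- Otherwise play it once, and complete it if it is then live and urgent.

The outcome is **loud** if it raises the current level, and **quiet** otherwise. Let $h_\tau$ be the probability of a loud outcome of level $\tau\in\{1,\dots,K,\infty\}$, and put $h=\sum_\tau h_\tau$. Let $j$ be the move's expected jackpot value $\mathbb E[Tr;\text{ jackpot}]$. The **mass** of the move is
$$(\text{its number of plays})/T+r(u)+h+j.$$

A move is an initial part of a completion, so $h+j<\eta$. Its mass is therefore at most $2\delta+(H+1)/T+\eta\le2\eta$. It follows that **all moves of one arm together have mass at most $5\eta$**. After each move, all live arms are non-urgent.

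A **search policy** starts from a position and makes moves adaptively. It ends at a jackpot or when it chooses to stop. On every run, the time used (including the opening) must be at most $T$, and the total mass at most $\Lambda$. Its *score* is the sum of

- $r(u)+j(1-t/T)$ for each move begun at time $t$;
- $\ell\varepsilon(1-t/T)$ if it stops at time $t$ at a finite level $\ell$.

Every run scores at most $\Lambda+H$. An opening that ends at time $t$ with a jackpot $u$ is given the score $(T-t)r(u)$.

**Lemma 10.** There is a deterministic search policy for each position such that the overall expected score is at least $1-O(\varepsilon)$.

*Proof.* Define a policy $\pi_1$ that performs the opening and then simulates $\pi_0$. A request for a live arm is answered by the first play of a move, and any further observations from that move are stored. A request for a mature arm is answered from the store. Once the store is empty, it is answered by privately simulating further observations from the posterior.

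Let $\sigma$ be the first time, at the end of a move or an opening completion, when one of these triggers holds:

- a jackpot has appeared;
- $M$ completions have been made;
- the total mass is at least $\Lambda-1$.

If $\pi_0$ halts first, $\sigma$ is that time. After $\sigma$, the policy $\pi_1$ continues the simulation, but answers requests for live arms by single plays.

When $\pi_0$ halts, at real time $t$, the policy $\pi_1$ spends the remaining $T-t$ plays on the mature arm with the largest posterior mean $r^{\max}$. Set $r^{\max}=0$ if there is no mature arm. Since $Mm\le\varepsilon T$, the number $T-t$ is at least the number of requests for mature arms. Put
$$X=\sum_{\text{requests for live arms}}r(u)+(T-t)r^{\max}.$$

*Comparison with $\pi_0$.* Replace the simulated observations by the arms' true later observations. This does not change the joint law of the observations seen. Let $r_i$ be the posterior mean of arm $i$ after $m$ observations, and let $\Delta=\max_{i\text{ mature}}|\theta_i-r_i|$. Each request for a mature arm is worth at most $r^{\max}+\Delta$. Hence
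$$\mathbb EX\ge V(T_0)-T\,\mathbb E\Delta.$$

Let $E_i$ be the event that arm $i$ reaches depth $m/2$. It is determined by that arm's first $m/2$ observations and by data independent of arm $i$. The posterior mean minimizes conditional squared error. So on $E_i$, the estimate $r_i$ is at least as accurate in mean square as the average of rewards $m/2+1,\dots,m$. Given $\mathcal D_i$, a reward has variance at most $B\theta_i$. Therefore
$$\mathbb E\Delta^2\le\sum_i\mathbb E[(\theta_i-r_i)^2;E_i]\le\frac{2B}m\sum_i\mathbb E[\theta_i;E_i].$$

In $\mathbb E[\theta_i;E_i]$ we may replace $\theta_i$ by its posterior mean at depth $m/2$. So this quantity is the same under the original $\pi_1$, which makes at most $T$ plays. Thus $\frac m2\sum_i\mathbb E[\theta_i;E_i]\le V=1$. It follows that
$$T\,\mathbb E\Delta\le\frac{2T\sqrt B}{m}\le\frac{2}{\delta\sqrt C}\le\varepsilon,$$
and so $\mathbb EX\ge1-O(\varepsilon)$.

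*Stopping at $\sigma$.* Up to $\sigma$, the level rises at most $K+1$ times. The expected jackpot value is at most $96$, by Lemma 4(a). So the expected total mass is $O(K)$.

Each urgent completion contributes at least $\eta$, in conditional expectation, to the number of level rises plus the jackpot value. Every other completion is of an arm that has accumulated mass at least $\eta$. So the expected number of completions is $O(K/\eta)$.

The last two triggers therefore have total probability $O(K/\Lambda+K/(\eta M))\le\varepsilon^3$. The first has probability at most $96\varepsilon^2$.

At $\sigma$, every live arm is at its root or is non-urgent, so it has $Tr\le H+1$. Apply Lemma 4(b), with $L$ the remaining time, to the part of $X$ earned after $\sigma$.

- On a jackpot $u$, we have $Lr^*\le Lr(u)+1$. Replacing that part by $Lr(u)$ loses $O(\varepsilon)$.
- On any other trigger, dropping that part loses at most $(H+1)\varepsilon^3+O(\varepsilon^{3/2})=O(\varepsilon)$.
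- With no trigger, rounding $Tr^{\max}$ down to $\ell\varepsilon$ loses at most $\varepsilon$.

Now measure the remaining time for a jackpot found by a move from the start of that move, which only increases its payoff. Replacing this payoff by its conditional expectation gives the score.

Given the position, $\pi_1$ up to $\sigma$ is a search policy. Its internal randomness consists of the opening observations and the simulation seeds, which are independent of the live arms. Fix them optimally. ∎

From now on, fix a position and its search policy, with expected score $F$.

### 5.2 A sampled tree

A **spine** from a given history is a run of the search policy, until it stops, in which every outcome is drawn conditionally on being quiet. The level is constant along a spine.

For each finite $\tau$ above that level, lay the numbers $h_\tau$ of the spine's moves end to end as intervals starting at $0$. Place marks at $\xi+\beta,\ \xi+2\beta,\dots$, where $\xi$ is uniform in $[0,\beta)$. The offset $\xi$ is drawn afresh for each spine and each $\tau$.

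If a move's interval contains a mark, attach a **$\tau$-branch** just before that move. That is, draw an alternative outcome of the move conditionally on level $\tau$, and grow a new spine recursively from the resulting history. Starting from the position, this defines a random tree. Every path takes at most $K$ branches.

Give each move, and the end of each spine, the weight $\beta^b\prod(1-h)$. Here $b$ counts the branches taken to reach it, and the product is over the earlier quiet moves on its path. Let $\Phi$ be the weighted sum of all scores in the tree.

**Lemma 11.** $\mathbb E\Phi\ge F-\varepsilon$.

*Proof.* For a move, let $h'_\tau$ be the length of the part of its interval that lies beyond $\beta$. Since $h_\tau<\beta$, the move has a $\tau$-branch with probability $h'_\tau/\beta$, given the spine.

Modify the real search process so that an outcome of finite level $\tau$ aborts the run with probability $1-h'_\tau/h_\tau$. For each current level and each $\tau$, the differences $h_\tau-h'_\tau$ sum to at most $\beta$. So the probability of aborting is at most $K^2\beta$. The modified expected score $F'$ therefore satisfies
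$$F'\ge F-K^2\beta(\Lambda+H)\ge F-\varepsilon.$$

A real run at one level can be generated by sampling a spine and then making each move loud independently, with its probabilities $h_\tau$. The first loud move ends this part of the run. Hence
$$F'=\mathbb E\sum_k\ \prod_{k'<k}\big(1-h^{(k')}\big)\Big(\text{score}_k+\sum_{\tau<\infty}h'^{(k)}_\tau F'_{k,\tau}\Big).$$
Here $k$ ranges over the moves and the final stop of the spine. The term $F'_{k,\tau}$ is the expected modified continuation score after a level-$\tau$ outcome of move $k$.

Since $\beta\cdot(h'_\tau/\beta)=h'_\tau$, the quantity $\mathbb E\Phi$ obeys the same recursion. Downward induction on the level gives $\mathbb E\Phi=F'$. ∎

Cut each spine into **segments**. Make a cut at each branch, and after each move at which the spine's accumulated mass passes a multiple of $\beta$. Append an empty *final* segment to hold the stopping score.

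Each segment has mass at most $\beta+2\eta\le2\beta$. Each spine has at most $2\Lambda/\beta+2$ segments. The children of a segment are its successor on the spine and the first segments of the branches at its end.

Every sampled tree therefore embeds in one fixed tree $\mathcal T$, which contains all possible successors and $\tau$-children within these bounds. Each node of $\mathcal T$ has a level. The number $N$ of nodes is bounded in terms of $K$, $\Lambda$ and $\beta$ only. In particular, **this bound does not depend on $\zeta$ or $\eta$**.

The **profile** $z$ of the sampled tree lists, for each node, the sums over its moves of
$$\text{plays}/T,\quad r,\quad j,\quad h_1,\dots,h_K,\quad h_\infty.$$
Unused nodes get zeros. Thus $z\in\mathbb R_{\ge0}^D$ with $D=N(K+4)$. We have $\|z\|_1\le N$ and $0\le\Phi\le NH$.

### 5.3 Independent arms can reproduce the profile

A **tree strategy** for one live arm visits the nodes of $\mathcal T$ in a fixed order, parents first. At each node it starts from a copy of the arm's state and accumulated mass at the end of the parent node. It then makes an adaptively chosen number of moves at the node's level, with outcomes conditioned to be quiet. Its random profile $z_i$ satisfies
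$$\|z_i\|_1\le\nu:=5\eta N.$$

Let $\mathcal C_i$ be the set of expected profiles of randomized tree strategies for arm $i$. As in Section 3, it is a linear image of a flow polytope. Each of its points is attained by a strategy that looks only at the current node, state and accumulated mass. Let $\mathcal C=\sum_i\mathcal C_i$, which is a compact convex set.

**Lemma 12.** If $\nu\le1/4$, then
$$\Pr\big(\operatorname{dist}_1(z,\mathcal C)>2\zeta\big)\le(2\lceil N/\zeta\rceil+1)^D\,e^{N-\zeta/\sqrt\nu}.$$

*Proof.* Let $\psi_i(a)=\max_{y\in\mathcal C_i}a\cdot y$. Then $\psi=\sum_i\psi_i$ is the support function of $\mathcal C$. Fix $a\in[-1,1]^D$, and put
$$s=\nu^{-1/2},\qquad Y_i=\exp(s\,a\cdot z_i-\|z_i\|_1).$$
The number $x=s\,a\cdot z_i$ has $|x|\le1/2$ and $x^2\le\|z_i\|_1$. So $Y_i\le e^{x-x^2}\le1+x$. Every tree strategy therefore has $\mathbb EY_i\le e^{s\psi_i(a)}$.

Generate the sampled tree node by node, parents first. The node to which a move belongs is known before its outcome is drawn. So this generation is an adaptive interleaving of the single-arm processes just defined, and $z=\sum_iz_i$. The offsets and loud outcomes act as outside randomness. An arm that is loud at a branch simply makes no moves in that branch.

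Let $f_i$ be the largest conditional expectation of $Y_i$ attainable from arm $i$'s current history in its single-arm process. A step of arm $i$ does not increase $f_i$ in expectation, and it leaves the other factors unchanged. So $\prod_if_i$ is a supermartingale, and
$$\mathbb E\exp(s\,a\cdot z-\|z\|_1)\le e^{s\psi(a)}.$$
Since $\|z\|_1\le N$, Markov's inequality gives
$$\Pr(a\cdot z>\psi(a)+\zeta)\le e^{N-s\zeta}.$$

By convex duality, $\operatorname{dist}_1(z,\mathcal C)=\max_{a\in[-1,1]^D}(a\cdot z-\psi(a))$. Round the coordinates of $a$ down to multiples of $1/\lceil N/\zeta\rceil$. This lowers $a\cdot z$ by at most $\zeta$. It does not increase $\psi(a)$, because $\mathcal C\subseteq\mathbb R_{\ge0}^D$. A union bound over the rounded vectors finishes the proof. ∎

Since $0\le\Phi\le NH$, we have $\Phi\ge\mathbb E\Phi-\varepsilon$ with probability at least $\varepsilon/(NH)$. For small $\eta$, this exceeds the bound in Lemma 12. So we can **fix** one sampled tree, and one tree strategy per arm, such that
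$$\Phi\ge F-2\varepsilon,\qquad\Big\|\sum_i\mathbb Ez_i-z\Big\|_1\le2\zeta.\tag{6}$$
We take strategies that look only at the node, state and accumulated mass.

For a segment $x$ of the fixed tree, use the following notation:

- $t_x$ is its starting time in the sampled history;
- $b_x$ is the number of branches on its path;
- $A_x$ is the sum of $h$ over the moves in its proper ancestors;
- $r_x$ and $j_x$ are its profile entries for $r$ and $j$.

Put $G_x=r_x+j_x(1-t_x/T)$ if $x$ is not final. Put $G_x=\ell\varepsilon(1-t_x/T)$ if $x$ is final and has level $\ell$. Since $1-h\le e^{-h}$,
$$\Phi\le\sum_x\beta^{b_x}e^{-A_x}G_x.\tag{7}$$

### 5.4 The protocol

The opening takes a bounded number of rounds. The transcript determines the next arm to complete, and that arm broadcasts its level. If it is a jackpot, it receives the remaining time. Otherwise, once the opening ends, a mature arm of the current level, if there is one, becomes the *leader*.

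The protocol then walks down the fixed tree for its position. At a non-final segment $x$ there is one *search round*. In it, each live arm runs its strategy for $x$ with real outcomes. An arm makes no more moves after a loud outcome. A broadcast follows.

- An arm that reached a jackpot reports it. It is played $T-t_x$ times, and the protocol ends.
- An arm with an unreported loud outcome of level $\tau$ reports it if $x$ has a $\tau$-child in the fixed tree. It becomes the leader, and the protocol moves to that child.
- On silence, the protocol moves to the successor of $x$.

At a final segment $x$, the leader is played $T-t_x$ times. The number of rounds depends only on $\varepsilon$.

**Accounting.** In a search round $l$, arm $i$ makes at most $m$ plays. Consider the event $S_l-n_{il}\le(1+\varepsilon)T-m$. Given the past, it is independent of arm $i$. It implies $S_l\le(1+\varepsilon)T$, and it is implied by $S_l\le(1+\varepsilon)T-m$. In every other round, the number of plays is known in advance.

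Hence $\operatorname{val}_{(1+\varepsilon)T}$ is at least the expected sum of $r(u)$ over the plays in rounds that end by time $(1+\varepsilon)T-m$. We bound this sum from below. Write $o(1)$ for a quantity that can be made arbitrarily small by the choice of $\zeta$ and then $\eta$.

**A coupling.** Sample the arms' tree strategies independently, with quiet outcomes, and let $\hat z$ be the total profile. Then toss an independent *coin* for every sampled move, which makes it loud with the true outcome probabilities. A real arm follows its sampled moves along the protocol's path until its first loud coin. This generates the correct law.

By independence and (6),
$$\mathbb E\|\hat z-\mathbb E\hat z\|_2^2\le\sum_i\mathbb E\|z_i\|_1^2\le\nu(N+2\zeta).$$
So $\|\hat z-z\|_1\le3\zeta$ with probability $1-o(1)$. Condition on sampled moves with this property.

**Reaching a segment.** Fix $x$, and let its path take branches of levels $\tau_1,\dots,\tau_b$. The $k$-th *window* is the part of the path that ends at the $k$-th branch and begins at the previous $\tau_k$-branch on the same spine. If there is no such branch, it begins at the start of that spine.

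Marks are $\beta$ apart, and the first mark is at least $\beta$. So in the fixed tree, the sum of $h_{\tau_k}$ over the $k$-th window is at least $\beta-\eta$. In $\hat z$ it is at least $\beta-\eta-3\zeta$.

Let $E_x$ be the event that the coins in the proper ancestors of $x$ satisfy these conditions:

- for each $k$, one coin in the $k$-th window is loud with level $\tau_k$;
- these $b$ coins belong to distinct arms;
- all other coins are quiet.

On $E_x$, each of these arms reports alone and at the intended branch, so the protocol reaches $x$.

One arm contributes at most $5\eta$ along a path. So requiring distinct arms removes at most $5K\eta$ from each window. Using $1-h\ge e^{-(1+\eta)h}$ for $h\le\eta$, we get
$$\Pr(E_x)\ge(\beta-\eta-3\zeta-5K\eta)^{b_x}\,e^{-(1+\eta)(A_x+3\zeta)}\ge\beta^{b_x}e^{-A_x}-o(1).\tag{8}$$

**Reward at a segment.** Condition on $E_x$. If $x$ is final, the leader earns at least $G_x$.

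Otherwise, consider a sampled move in $x$ by an arm other than the $b$ loud ones. With probability at least $1-2\beta-3\zeta\ge1-3\beta$, all other coins of $x$ are quiet. In that case the move is made. If it finds a jackpot, its arm is then played $T-t_x$ times. So in that case the move earns $r+j(1-t_x/T)$ in expectation.

The excluded arms have total mass at most $5K\eta$. Summing over the moves gives at least $(1-3\beta)G_x-o(1)$.

On all the events counted here, at most $K+1$ moves are loud. So the total time, including the opening and the last $T-t_x$ plays, is at most
$$t_x+(2\beta+3\zeta)T+(K+1)m+(T-t_x)\le(1+\varepsilon)T-m.$$
All these rewards therefore count.

Sum over the at most $N$ segments. By (6), (7) and (8), the value from the position is at least
$$(1-3\beta)\sum_x\beta^{b_x}e^{-A_x}G_x-o(1)\ \ge\ (1-\varepsilon)F-3\varepsilon.$$
Averaging over the opening and applying Lemma 10 proves Proposition 9. ∎

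## 6. Proofs of Theorems 1 and 2

Let $T^*$ be the input horizon. We may assume $V(T^*)>0$. If $T^*<3/\varepsilon$, only polynomially many joint states are reachable, and dynamic programming finds an optimal policy.

Otherwise put $T=\lfloor T^*/(1+2\varepsilon)\rfloor\ge1/\varepsilon$. Then $T^*-T\le3\varepsilon T^*$. Lemma 4(c), applied with horizon $T^*$, gives
$$V(T)\ge(1-264\varepsilon)V(T^*)\ge V(T^*)/2.$$

Take $C$ and a round bound $d_1$ from Proposition 9.

For Theorem 2, suppose $V(T^*)\ge2CB$. Then $V(T)\ge CB$, so Proposition 9 applies. Put $d=d_1$.

For Theorem 1, take a round bound $d_2$ from Proposition 6 with the constant $CB$, and put $d=\max\{d_1,d_2\}$. Either $V(T)\ge CB$ or $V(T)\le CB$, so one of the two propositions applies. The algorithm need not know which.

In each case some $d$-round protocol has $\operatorname{val}_{(1+\varepsilon)T}\ge(1-O(\varepsilon))V(T)$. Proposition 5 computes a protocol with $\operatorname{val}_{(1+2\varepsilon)T}\ge(1-O(\varepsilon))V(T)$. Run it and stop after $T^*$ plays. This policy earns at least $(1-O(\varepsilon))V(T^*)$. Rescaling $\varepsilon$ proves both theorems. ∎
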